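\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CD}{\mathcal D}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CS}{\mathcal S}
\newcommand{\FC}{\mathfrak C}
\newcommand{\Fg}{\mathfrak g}
\newcommand{\Fo}{\mathfrak o}
\newcommand{\Fp}{\mathfrak p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\tr}{\operatorname{tr}}
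\newcommand{\val}{\operatorname{val}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\RTF}{\mathrm{RTF}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ud}{\,\mathrm d}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Relative functoriality and a lifting to $E_6$]{Relative Functoriality for Symmetric Spaces of Jordan Algebras and a Lifting to $E_6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The automorphic spectrum of a spherical variety is expected to be accessible through a comparison of its relative trace formula with a Kuznetsov formula weighted by an $L$-value. We prove a global comparison of this kind, over any number field, for inner and outer forms of $\GL_{2n}/\Sp_{2n}$ in every rank and of $E_6/F_4$. As an application, we lift cuspidal representations of $\GL_3$ and stable cuspidal representations of $\mathrm U_3$ to groups of type $E_6$, including groups that are not quasi-split and groups that are anisotropic. The lifts have non-zero $F_4$-periods, which we express through a Rankin--Selberg or Asai $L$-value at $4$. For outer forms, the Satake parameters of the lifts are identified at the split places.
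\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1977, D.~Zagier \cite{Zag77} found a deformation of the Selberg trace formula in which a cusp form is weighted by $L(s,\Ad)/L(1,\Ad)$; see also \cite{JZ87}. In his thesis \cite{Rud90}, Z.~Rudnick recovered the trace formula itself by inserting the adjoint $L$-function into the Petersson formula.

The conjectures of Y.~Sakellaridis and A.~Venkatesh \cite{SV17} give such weights a second meaning. A spherical $G$-variety $X$ has a dual group and an $L$-value $L_X$. The automorphic representations of $G$ with a non-zero $X$-period should be lifts from the corresponding group $G_X$, and the square of the period should be $L_X/L(1,\Ad)$. Sakellaridis proposed to prove this by comparing the relative trace formula of $X$ with a Kuznetsov formula weighted by $L_X$. He did so for a torus in $\PGL_2$ in \cite{Sak19}, and he constructed the local transfer for varieties of rank one in \cite{Sak21}. Z.~Li \cite{Li25} proved the fundamental lemma for the classical varieties of rank one, and described the global comparison and the resulting functoriality as the aim of the theory. In rank one, the liftings can also be reached by theta correspondences; see \cite{GW21,Sha25}.

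In this paper, we carry out a global comparison in higher rank, and we use it to prove a case of functoriality for which we know no other method. The varieties are the forms of $\GL_{2n}/\Sp_{2n}$ and $E_6/F_4$ attached to Jordan algebras. Their $L$-values are $L(2,\Ad)$ and $L(4,\Ad)$, so they are higher rank analogues of the varieties of type $D_n$ in \cite{Li25}. We show that their relative trace formulae are the values at $s=2$ and $s=4$ of Zagier's deformation for $\GL_n$, or of its twisted form. That deformation unfolds to Whittaker functions, and the unfolding takes the place of a Poisson summation formula for transfer operators.

For split $\GL_{2n}$, the distinguished discrete spectrum was determined by H.~Jacquet and S.~Rallis \cite{JR92} and by O.~Offen \cite{Off06}. For the quasi-split unitary group, Z.~Li and D.~Liu \cite{LL26} recently compared the geometric side with that of a trace formula on $\GL_{2n}$ over the quadratic extension. For a quasi-split group of type $E_6$, one would look for our lifts among residues of Eisenstein series from a Levi subgroup of type $A_2\times A_2$. The other groups of type $E_6$ considered here have no such Levi subgroup, and they are the main point of the paper.

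\subsection{Relative trace formulae and the lifting}\label{ssec_main}

Let $k$ be a number field with adeles $\BA$. Let $E$ be a quadratic \'etale $k$-algebra, with conjugation $x\mapsto\bar x$ and quadratic character $\eta$. Let $C$ be a quaternion or octonion algebra over $k$, and write $\dim C=2m$. We take $n\geq2$ if $m=2$, and $n=3$ if $m=4$. For an invertible diagonal matrix $\gamma$ over $k$, consider the Jordan algebra
\[
J=H_n(C,\gamma):=\{x\in\Mat_n(C)\mid \gamma^{-1}x^*\gamma=x\},
\]
where $x^*$ is the conjugate transpose with respect to $C$. Write $N$ for its generic norm, $T$ for its trace form, and $\chi_x(z)=N(z-x)$. Over $\BR$, we call $J$ \emph{Euclidean} if $T$ is positive definite. Put
\[
X:=\{x\in(J\otimes E)^\times\mid\bar x=x^{-1}\}.
\]
This is a symmetric space $G/H$, where $H$ is the stabilizer of $1$.
\begin{itemize}
\item If $m=2$, then $G=\{g\in\GL_n(C\otimes E)\mid \bar g\gamma^{-1}g^*\gamma=1\}$, acting by $x\mapsto gx\gamma^{-1}g^*\gamma$. It is a form of $\GL_{2n}$, and $H$ is a form of $\Sp_{2n}$.
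\item If $m=4$, then $G$ is the group of similitudes $g$ of $N$ on $J\otimes E$ with $\bar g={}^tg^{-1}$, the transpose being taken with respect to $T$. Its derived group is simply connected of type $E_6$, and $H=\Aut(J)$ is of type $F_4$.
\end{itemize}
When $E$ is split, we identify $X$ with $J^\times$ by the first projection.

Let $\nu$ be a good place (Section \ref{ssec_not}) that splits in $E$. Let $\Delta_i$ be the leading principal minors on $J$, and put $a_i=\Delta_i/\Delta_{i-1}$. The stabilizer $P(X)$ of $\{\Delta_1\cdots\Delta_n\neq0\}$ is a parabolic subgroup of $G$. It acts on $a_i$ through a character, which we also call $a_i$. For $t=(q^{-z_1},\dots,q^{-z_n})$, let $\sigma(t)$ be the unramified constituent of the normalized induction of $\prod|a_i|^{z_i}$ from $P(X)$. It depends only on $t$ up to permutation. If $m=2$, its Satake parameter is $(t_iq^{\pm1/2})$. If $m=4$, its eigenvalues in a $27$-dimensional representation of $G^\vee$ are
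\begin{equation}\label{eq_27}
t_iq^j\ \ (-3\leq j\leq3),\qquad t_i,\qquad t_1t_2t_3/t_i^2\qquad(i=1,2,3).
\end{equation}
This is the transfer attached to $\SL_3\times G_2\subset E_6$ and the principal $\SL_2$ of $G_2$.

Let $A=\BR_{>0}\subset k_\infty^\times$ if $E$ is split and $A=1$ otherwise, and put $[G]=G(k)A\backslash G(\BA)$. Call a unitary cuspidal representation $\Pi$ of $\GL_n(\BA_E)$ \emph{distinguished} if its Asai $L$-function $L(s,\Pi,\As)$ has a pole at $s=1$. For split $E$, this means that $\Pi=\pi\boxtimes\pi^\vee$, and we assume that $A$ acts trivially on $\pi$. For a field $E$ and $n=3$, these are the cuspidal standard base changes from $\mathrm U_3$. An irreducible representation $\tau$ of $G(\BA)$ is a \emph{lift} of $\Pi$ if $\tau_\nu\cong\sigma(t_\nu)$ for almost all $\nu$ split in $E$, where $t_\nu$ is the Satake parameter of the first factor of $\Pi_\nu$. Write $\rho_i=\frac{n+1}2-i$.

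\begin{thm}\label{thm_lift}
Let $n\leq3$ and let $\Pi$ be distinguished. At every real place $\nu$ where $J$ is Euclidean, assume that $E_\nu=\BC$ and that $\Pi_\nu$ is induced from characters $(z/\bar z)^{l_i}$, with $l_i\in\BZ$ and $l_i-l_{i+1}\geq m$.

Then $\Pi$ has a lift $\tau$ in the discrete spectrum of $L^2([G])$ on which the period over $H(k)\backslash H(\BA)$ converges and is non-zero. At the Euclidean places, $\tau_\nu$ is the representation of the compact group $G(k_\nu)$ with extreme weight $\prod a_i^{l_i-m\rho_i}$.
\end{thm}

If $E$ is split, then $G$ does not depend on $\gamma$, and $\gamma=\diag(1,1,-1)$ has no Euclidean place. We therefore obtain the following.

\begin{cor}
Let $C$ be any octonion algebra over $k$, and let $G$ be the similitude group of the cubic norm of $H_3(C,1)$. Every unitary cuspidal representation $\pi$ of $\GL_3(\BA)$ has a weak functorial lift to a discrete automorphic representation of $G(\BA)$, with Satake parameters \eqref{eq_27} at almost all places.
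\end{cor}

All five real forms of $E_6$ occur in Theorem \ref{thm_lift}. If there is a Euclidean place, then $G$ is anisotropic.

We now describe the comparison. For a Schwartz function $\Phi$ on $X(\BA)$, put
\[
\theta_\Phi(g):=\int_A\sum_{x\in X(k)}\Phi(a\,g^{-1}x)\ud a,\qquad
\RTF(\Phi):=\int_{H(k)\backslash H(\BA)}\theta_\Phi(h)\ud h,
\]
where $a$ acts on $J$ as a scalar. We shall see that $\theta_\Phi\in L^2([G])$. Let $\RTF_\Pi(\Phi)$ be the $H$-period of the projection of $\theta_\Phi$ to the closed span of the discrete lifts of $\Pi$. This is the sum of the relative characters, that is, of the squared $H$-periods, of those lifts.

On the other side, $\GL_n(E)$ acts by $g\cdot y=gy\bar g^{-1}$ on
\[
Y:=\{y\in\GL_n(E)\mid\bar y=y^{-1}\}.
\]
The characteristic polynomial $\chi$ maps $X$ and $Y$ to the same variety $\FC$, which consists of the monic polynomials $c$ of degree $n$ over $E$ with $c(0)\bar c(z)=z^nc(1/z)$. Let $P\subset\GL_n$ be the stabilizer of $v_0=(0,\dots,0,1)$, and let $U$ be the upper unitriangular group. Put
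\[
\delta(y,v):=\det(v;vy;\dots;vy^{n-1}),\qquad\delta(y):=\delta(y,v_0).
\]

\begin{dfn}
A local test function on $X$ or $Y$ is a Schwartz function whose support has relatively compact image in $\FC$. Test functions $\Phi$ on $X(k_\nu)$ and $f$ on $Y(k_\nu)$ match if
\[
\chi_*(\Phi\ud x)=\chi_*\big(f\,|\delta|_E^{(m-1)/2}\ud y\big).
\]
\end{dfn}

Let $1_X$ and $1_Y$ be the characteristic functions of the integral points. At a good split place, let $\lambda_X$ be the homomorphism from the spherical Hecke algebra of $G$ to that of $\GL_n$ which is dual to $t\mapsto\sigma(t)$.

\begin{thm}\label{thm_fl}
At a good place, $1_X$ matches $\kappa_n1_Y$, where $\kappa_n=\prod_{i=1}^{n-1}\frac{1-q^{-im}}{1-q^{-i}}$. If the place splits in $E$, then $h\star1_X$ matches $\kappa_n\lambda_X(h)\star1_Y$ for every spherical Hecke element $h$.
\end{thm}

For a Whittaker function $W$ on $\GL_n(E_\nu)$, with respect to a character trivial on $U(k_\nu)$, put
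\[
Z_\nu(W,s):=\int_{U(k_\nu)\backslash P(k_\nu)}W(p)|\det p|^{s-1}\ud p,\qquad
\langle W,W\rangle:=\int_{U(E_\nu)\backslash P(E_\nu)}|W|^2.
\]
If $\Pi$ is distinguished, then $Z_\nu(\cdot,1)$ is a non-zero $\GL_n(k_\nu)$-invariant form on $\Pi_\nu$ \cite{Fli88}. Define a smooth vector $W_f$ of $\Pi_\nu$ and a local relative character by
\[
\langle W_f,W\rangle=\int_{\GL_n(k_\nu)\backslash\GL_n(E_\nu)}f(g^{-1}\cdot1)\overline{Z_\nu(\Pi_\nu(g)W,1)}\ud g,\qquad I_{\Pi_\nu}(f):=Z_\nu(W_f,m).
\]

At a finite place, let $I^+\subset\GL_n(\Fo)$ be the group of matrices that are upper unitriangular modulo $\Fp$. Let $\psi_1$ be an additive character of conductor $\Fp$, and put $\psi_I(u)=\psi_1(\sum u_{i,i+1})$. Let $S$ be a finite set outside which all places are good. We call a pair $\Phi=\otimes\Phi_\nu$, $f=\otimes f_\nu$ \emph{admissible} if its components are $1_X,1_Y$ outside $S$, match at the places of $S$, and satisfy two conditions:
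\begin{itemize}
\item[(A)] At some finite split place in $S$, the function $f_\nu$ on $\GL_n(k_\nu)$ is supported on $\delta\neq0$, and $f_\nu(uyu')=\psi_I(uu')f_\nu(y)$ for $u,u'\in I^+\cap P$.
\item[(B)] At some place in $S$, both $\Phi_\nu$ and $f_\nu$ are supported over separable polynomials.
\end{itemize}

\begin{thm}\label{thm_cmp}
Let $(\Phi,f)$ be admissible, and let $\Pi$ be distinguished and unramified outside $S$. Then
\[
\RTF_\Pi(\Phi)=\frac{c_E}{\prod_{i=1}^n\zeta^S(im)}\cdot\frac{L^S(m,\Pi,\As)}{L^{S,*}(1,\Pi,\As\otimes\eta)}\prod_{\nu\in S}I_{\Pi_\nu}(f_\nu).
\]
Here $c_E=1$ if $E$ is split, $c_E=\frac12$ otherwise, and $*$ denotes the leading Laurent coefficient.
\end{thm}

Conditions (A) and (B) can be met at places where $\Pi$ is unramified. This is why Theorem \ref{thm_lift} has no hypothesis at finite places.

\begin{rmk}
Theorems \ref{thm_fl} and \ref{thm_cmp} hold in every rank, but we prove the non-vanishing of all local factors only for $n\leq3$. When $E$ is a field, we do not determine $\tau_\nu$ at the inert places. We also prove neither a multiplicity formula nor that every distinguished representation of $G$ is a lift.
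\end{rmk}

\subsection{The organization of the paper}

Section \ref{sec_pre} collects the background. Section \ref{sec_weil} shows that a refinement of matching is preserved by the Fourier transform. The induction on partial Fourier transforms is modelled on W.~Zhang's \cite{Zha14a}. The weight $|\delta|^{m-1}$ is suggested by the realization of Jack polynomials as vector-valued characters of $\GL_n$ in \cite{EFK95}.

Section \ref{sec_fl} proves Theorem \ref{thm_fl}. For the unit element we adapt the argument of R.~Beuzart-Plessis \cite{BP21a}. The idea of reaching Hecke elements by Fourier transforms is due to Jacquet \cite{Jac05}; compare the use of gamma factors by Z.~Mao and C.~Wan \cite{MW26}.

Section \ref{sec_nv} constructs enough matching functions. It combines descent and homogeneity, as in \cite{AG09,Zha14a,Xue19}. Theorem \ref{thm_cmp} is proved in Section \ref{sec_cmp}, and Theorem \ref{thm_lift} in Section \ref{sec_lift}.

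\subsection{Notations}\label{ssec_not}
\begin{itemize}
\item $F$ is a local field of characteristic zero. In the non-Archimedean case, $\Fo,\Fp,\varpi,q$ have their usual meanings. We write $\CS(\cdot)$ for Schwartz functions.
\item $\Fg=\Mat_n$, and $r=\dim J/n=1+m(n-1)$.
\item We fix a non-trivial character $\psi$ of $\BA/k$, and $\iota\in E^\times$ with $\bar\iota=-\iota$. The measure on $k_\nu$ is self-dual, and that on $E_\nu$ is the product measure in the basis $1,\iota$. Fourier transforms on $J$ and $\Fg$ use $\psi\circ T$ and self-dual measures.
\item The groups $\GL_n,P,U$, over $k$ or $E$, carry the measures of their standard right invariant gauge forms at places of $S$. Outside $S$, their integral points have volume one.
\item Matching uses the quotient gauge form on $Y$ and a fixed invariant gauge form on $X$. The group $H(\BA)$ has the Tamagawa measure, and $\mathrm da=\mathrm d\log|a|_\BA^n$ if $A\neq1$.
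\item A finite place is \emph{good} if $q$ is odd, $q>n+1$, $\psi$ is unramified, and $E,\iota,C,\gamma$ and the gauge forms have good reduction.
\item Groups act on functions by $(g\Phi)(x)=\Phi(g^{-1}x)$, and $\star$ is the corresponding convolution.
\end{itemize}

\section{Preliminaries}\label{sec_pre}

In Sections \ref{sec_pre}--\ref{sec_nv} we work over $F$. For the purpose of induction, we also allow $n=1$, and $n=2$ with $m=4$.

\subsection{Jordan algebras}

We use the following standard facts; see \cite{Jac68,FK94,SV00}.

Let $\CP$ be the variety of primitive idempotents of $J$. For $e\in\CP(F)$, the pair $(J,e)$ is isomorphic to some $(H_n(C,\gamma'),e_n)$, where $e_i$ are the diagonal idempotents. The Peirce decomposition is $J=J'\oplus V\oplus Fe$, with $J'$ of degree $n-1$ and $V\cong C^{n-1}$. Write $x=(x',u,a)$. For $y\in J'$, put $Q_y(u)=T(y,u^2)$, and let $Q=Q_1$. Then
\begin{equation}\label{eq_schur}
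\frac{\chi_x(z)}{\chi_{x'}(z)}=z-a-Q_{(z-x')^{-1}}(u)=T\big(e,(z-x)^{-1}\big)^{-1}.
\end{equation}
If $Q(u)\neq0$, then $u^2=Q(u)(e_u+e)$ for a primitive idempotent $e_u$ of $J'$.

For invertible $y$, the form $Q_y$ is an orthogonal sum of $n-1$ multiples of the norm of $C$. Its determinant relative to $Q$ is $N(y)^{2m}$, and its dual form is $Q_{y^{-1}}$. All non-zero multiples of the norm of $C$ have the same Weil index $\epsilon=\pm1$. Weil's formula therefore reads
\begin{equation}\label{eq_weil}
\int_V\widehat\phi(u)\psi(Q_y(u))\ud u=\epsilon^{n-1}|N(y)|^{-m}\int_V\phi(u)\psi(-Q_{y^{-1}}(u))\ud u .
\end{equation}
All this applies also to $\Fg=H_n(F\times F,1)$, with $m=\epsilon=1$. In that case $u=(b,c)$ consists of a column and a row, and $Q_y(u)=cyb$.

Define
\[
\inv(x,e):=\big(\chi_x,T(e,x),\dots,T(e,x^{n-1})\big)\in F^{2n-1},\qquad\inv(x):=\inv(x,e_n).
\]
By \eqref{eq_schur}, a polynomial automorphism of $F^{2n-1}$, the same for $J$ and $\Fg$, turns $\inv(x,e)$ into
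\begin{equation}\label{eq_coord}
\big(\chi_{x'},\ a,\ Q(u),Q_{x'}(u),\dots,Q_{x'^{\,n-2}}(u)\big).
\end{equation}

For given $C$ and $n$, the algebra $J$ is unique up to isomorphism, unless $F=\BR$ and $C$ is a division algebra. In that case, for $n=2,3$, there is exactly one non-Euclidean algebra.

\begin{lem}\label{lem_sub}
Suppose that $F$ is non-Archimedean, or that $n\leq3$ and $J$ is not Euclidean. For every monic $c\in F[z]$ of degree $n$, there is a pair $(x,e)$ with $\chi_x=c$ such that $\inv(\cdot,e)$ is a submersion at $x$.
\end{lem}

\begin{proof}
Choose a linear form $\ell$ on $R=F[z]/c$ with $\ell(1)=1$ such that the form $\ell(ab)$ is non-degenerate, and indefinite if $F=\BR$. The self-adjoint elements of $\mathrm{End}(R)\otimes C$ form an algebra isomorphic to $J$. Let $x$ be multiplication by $z$, and let $e$ be the orthogonal projection to $F\cdot1$. Then $T(e,x^i)=\ell(z^i)$. Nearby pairs $(c,\ell)$ give isometric forms, by isometries that fix $1$ and vary analytically. This gives a local section of $\inv(\cdot,e)$.
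\end{proof}

\subsection{The mirabolic quotient}

We have $\delta(g^{-1}yg,vg)=\delta(y,v)\det g$, and $\delta(y)=\pm\delta(y',c)$ for $y=(y',(b,c),a)$. By the theory of companion matrices, $P$ acts simply transitively on each fiber of $\chi$ in $\{\delta\neq0\}\subset\Fg$. The map $\inv$ is a surjective submersion on this set.

Call a generalized function $D$ on $\Fg$ \emph{equivariant} if $D(p^{-1}yp)=|\det p|^{m-1}D(y)$ for $p\in P$. It is then the restriction to $v=v_0$ of a unique generalized function $\widetilde D$ on $\Fg\times(F^n\setminus0)$ with
\[
\widetilde D(g^{-1}yg,vg)=|\det g|^{m-1}\widetilde D(y,v).
\]
On $\delta\neq0$, we have $D=|\delta|^{m-1}D_\FC\circ\chi$ for a generalized function $D_\FC$ of the characteristic polynomial.

\begin{lem}\label{lem_tate}
Let $D$ be equivariant.
\begin{itemize}
\item[(1)] Let $y=y_1\oplus y_2$ with $\chi_{y_1},\chi_{y_2}$ coprime, and let $v_1\neq0$. If $\widetilde D$ vanishes near $(y,(v_1,v_2))$ for all $v_2\neq0$, then it vanishes near $(y,(v_1,0))$.
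\item[(2)] If $D$ vanishes on $\delta\neq0$, then it vanishes over the separable polynomials.
\end{itemize}
\end{lem}

\begin{proof}
Near $y$, the block diagonal matrices are transversal to the conjugacy classes, so we may restrict $\widetilde D$ to them. Let $n_2$ be the size of $y_2$. The center of $\GL_{n_2}$ shows that the restriction is homogeneous in $v_2$ of degree $n_2(m-1)>0$. A homogeneous generalized function supported on $v_2=0$ has degree at most $-n_2$. This proves (1).

If $\chi_y$ is separable, decompose $F^n$ into irreducible $F[y]$-modules. Then $\delta(y,v)\neq0$ exactly when no component of $v$ is zero. So (2) follows from (1) by induction on the number of zero components.
\end{proof}

\subsection{Cayley transforms}\label{ssec_cay}

For $\alpha\in E$ with $\alpha\bar\alpha=1$, the map
\[
x\mapsto\alpha(x+\iota)(x-\iota)^{-1}
\]
identifies $\{x\in J\mid\chi_x(\iota)\in E^\times\}$ with $\{x\in X\mid\chi_x(\alpha)\in E^\times\}$. The same formula works for $\Fg$ and $Y$. The two maps are equivariant for $H$ and $\GL_n$, and they induce the same chart of $\FC$. These charts cover $\FC$.

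The Jacobians are invariant and nowhere zero, so they are functions of $\chi$. The pull-back of $\delta$ is
\[
\pm(2\alpha\iota)^{n(n-1)/2}\det(y-\iota)^{1-n}\delta(y).
\]
In a chart, matching is therefore the equality of $\chi_*(\Phi\ud x)$ and $\chi_*(f|\delta|^{m-1}\ud y)$ for the additive measures on $J$ and $\Fg$, up to a fixed smooth positive function of $\chi$.

\subsection{Spherical transforms}

Suppose that the place is good and split. For $\Phi\in C_c^\infty(J^\times)$ and $\Re(z_i-z_{i+1})\geq m$, put
\[
\omega_z(\Phi):=\int_{J}\Phi(x)\prod_i|a_i(x)|^{z_i-m\rho_i}\,|N(x)|^{-r}\ud x,\qquad t_i=q^{-z_i}.
\]
The square root of the modular character of $P(X)$ is $\prod|a_i|^{-m\rho_i}$. So $g\mapsto\omega_z(g\Phi)$ lies in the induced representation that defines $\sigma(t)$. For $G(\Fo)$-invariant $\Phi$, we get
\begin{equation}\label{eq_eigen}
\omega_z(h\star\Phi)=\widehat{\lambda_X(h)}(t)\,\omega_z(\Phi),
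\end{equation}
where the hat denotes the Satake transform. The same definition, with $m=1$, applies to bi-invariant functions on $\GL_n$.

\begin{lem}\label{lem_inj}
A $G(\Fo)$-invariant function $\Phi\in C_c^\infty(J^\times)$ is determined by the numbers $\omega_z(\Phi)$. The same holds for $\GL_n$.
\end{lem}

\begin{proof}
By elementary divisors, the orbits are represented by $\diag(\varpi^{\lambda_i})$ with $\lambda_1\leq\dots\leq\lambda_n$. On such an orbit, $\val\Delta_i\geq\lambda_1+\dots+\lambda_i$, with equality for all $i$ on a non-empty open set. The transform of its characteristic function is thus a series in $t$ whose lowest term is a non-zero multiple of $t^\lambda$. These series are linearly independent.
\end{proof}

\section{Transfer from Weil representations}\label{sec_weil}

\begin{dfn}
Let $\Phi=(J_i,e^{(i)},\Phi_i)_i$ be a finite family, where $J_i=H_n(C,\gamma^{(i)})$, $e^{(i)}$ is a primitive idempotent of $J_i$, and $\Phi_i\in\CS(J_i)$. For $f\in\CS(\Fg)$, write $\Phi\approx f$ if
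\[
\sum_i\inv(\cdot,e^{(i)})_*(\Phi_i\ud x)=\inv_*(f|\delta|^{m-1}\ud y).
\]
A single function on $J$ is regarded as a family with idempotent $e_n$.
\end{dfn}

This implies the equality of the images under $\chi$. It is preserved when both sides are multiplied by the same function of $\chi$.

Let $\CQ$ be the variety of pairs of a row $v$ and a column $w$ with $vw=1$.

\begin{lem}\label{lem_avg}
\begin{itemize}
\item[(1)] Let $M$ be a smooth affine variety with a morphism $e:M\to\CP$. For a Schwartz measure $\phi$ on $J\times M$, there is a family on $J$ whose image is the image of $\phi$ under $(x,u)\mapsto\inv(x,e(u))$.
\item[(2)] For a Schwartz measure $\phi$ on $\Fg\times\CQ$, there is an $f\in\CS(\Fg)$ such that $\inv_*(f|\delta|^{m-1}\ud y)$ is the image of $|\delta(y,v)|^{m-1}\phi$ under $\inv(y,wv)$. Moreover, $D(f)=\widetilde D(\phi)$ for every tempered equivariant $D$.
\end{itemize}
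Both constructions are continuous and commute with the Fourier transform on $J$ or $\Fg$.
\end{lem}

\begin{proof}
The group $\Aut(J)(F)$ has finitely many orbits on $\CP(F)$, with representatives $e^{(i)}$. Write $e(u)=h(u)e^{(i)}$, with $h$ measurable and locally bounded. In the Archimedean case, take $h$ semialgebraic and of polynomial growth. Put $\Phi_i(x)=\int\phi(h(u)x,u)$, the integral being over the preimage of the $i$-th orbit.

For (2), choose $g=g(v,w)$ in the same way, with $v=v_0g$ and $w=g^{-1}\,{}^tv_0$. Put $f(y)=\int_\CQ\phi(g^{-1}yg,v,w)|\det g|^{m-1}$. All the assertions follow by changes of variables, since automorphisms preserve $T$.
\end{proof}

\begin{lem}\label{lem_partial}
Let $\mathbb F_V$ be the partial Fourier transform in $u$. If $\Phi\approx f$, then $\epsilon^{n-1}\mathbb F_V\Phi\approx\mathbb F_Vf$.
\end{lem}

\begin{proof}
Use the coordinates \eqref{eq_coord}, and take the Fourier transform of the image of $\Phi$ in the last $n-1$ of them. The dual variable is a polynomial $p$ modulo $c'=\chi_{x'}$. At a separable $c'$, the result is the sum over the family of
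\[
B_\Phi(c',a,p)=\int_{\chi_{x'}=c'}\int_V\Phi(x',u,a)\psi(Q_{p(x')}(u))\ud u.
\]
Define $B_f$ likewise, with the weight $|\delta(y',c)|^{m-1}$. Then $\Phi\approx f$ means $B_\Phi=B_f$. For $p$ prime to $c'$, formula \eqref{eq_weil} gives
\[
B_{\mathbb F_V\Phi}(c',a,p)=\epsilon^{n-1}|\mathrm{Res}(c',p)|^{-m}B_\Phi(c',a,-p^{-1}).
\]
On $\Fg$, put $\beta=p(y')$. Fourier inversion in $b$ gives
\[
\iint\mathbb F_Vf(b,c)|\delta(y',c)|^{m-1}\psi(c\beta b)\ud b\ud c=\iint f(b,-c\beta)|\delta(y',c)|^{m-1}\psi(cb)\ud b\ud c.
\]
Replace $c$ by $-c\beta^{-1}$. The Jacobian is $|\det\beta|^{-1}$. Since $\beta$ commutes with $y'$, the weight contributes $|\det\beta|^{1-m}$. So $B_f$ satisfies the same identity as $B_\Phi$, without the sign.
\end{proof}

\begin{prp}\label{prp_fourier}
If $\Phi\approx f$, then $\epsilon^{n(n-1)/2}\,\widehat\Phi\approx\widehat f$.
\end{prp}

\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. The transform in $a$ preserves $\approx$, because $a$ is one of the coordinates \eqref{eq_coord}, and neither $\delta$ nor the other coordinates depend on it. The transform in $u$ is Lemma \ref{lem_partial}.

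For the transform in $x'$, disintegrate over $a$ and $t=Q(u)\neq0$. On such a fiber, $Q_{x'^{\,i}}(u)=t\,T(e_u,x'^{\,i})$, so the remaining coordinates amount to $\inv(x',e_u)$. On $\Fg$, we have $(c,b/t)\in\CQ$, and the weight is $|\delta(y',c)|^{m-1}$. Lemma \ref{lem_avg} gives a family $\Phi_{t,a}$ and a function $f_{t,a}$ in degree $n-1$. The relation $\Phi\approx f$ holds if and only if $\Phi_{t,a}\approx f_{t,a}$ for almost all $(t,a)$. Their construction commutes with the transform in $x'$, so the induction hypothesis applies.
\end{proof}

Suppose that $E$ is split. We say that $\Phi\in C_c^\infty(J^\times)$ and $f\in C_c^\infty(\GL_n)$ \emph{match strongly} if
\[
|N|^{-r/2}\Phi\approx|\det|^{-n/2}f.
\]
The invariant measures are $|N|^{-r}\ud x$ and $|\det|^{-n}\ud y$. We have $|\delta|_E^{1/2}=|\delta|\,|\det|^{(1-n)/2}$ and $r=n+(m-1)(n-1)$. Hence strong matching is the definition of matching with $\chi$ replaced by $\inv$. In this form, it is visibly preserved by scalar dilations. It is also preserved by inversion, because $\inv(x^{-1})$ is a universal rational function of $\inv(x)$ and $|\delta|_E$ is invariant.

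\section{Fundamental lemma}\label{sec_fl}

In this section the place is good. In particular, $C$ is split and $\epsilon=1$.

\subsection{Matching of unit elements}

\begin{prp}\label{prp_unit}
We have $1_{J(\Fo)}\approx\kappa_n1_{\Fg(\Fo)}$.
\end{prp}

\begin{proof}
We use induction on $n$, starting from $n=1$. The Weil representations of $\SL_2(F)$ for the split forms $Q$ act on $\CS(J)$ and $\CS(\Fg)$ in the variable $u$. The unipotent element $\mathbf n(\beta)$ acts by $\psi(\beta Q(u))$, and the Weyl element acts by $\mathbb F_V$. By Lemma \ref{lem_partial}, these actions descend to the space of measures
\[
\inv_*(\Phi\ud x)-\inv_*(f|\delta|^{m-1}\ud y).
\]
Let $\mu$ be the measure given by the two functions in the statement. It is fixed by the Weyl element.

Let $t$ be a unit. The set $\{u\in V(\Fo)\mid Q(u)=t\}$ has volume $1-q^{-m(n-1)}$. For each such $u$, the idempotent $e_u$ is conjugate to $e_{n-1}$ under $\Aut(J')(\Fo)$. This is Witt's theorem over $\Fo$, for a symplectic lattice if $m=2$ and for a quadratic lattice if $m=4$. On $\Fg$, the corresponding volume is $1-q^{-(n-1)}$, and $\GL_{n-1}(\Fo)$ is transitive on $\CQ(\Fo)$. The ratio of the two volumes is $\kappa_n/\kappa_{n-1}$. By induction, $\mu$ vanishes where $Q(u)$ is a unit.

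Thus $\mu$ is supported on $Q(u)\in\Fp$, and is fixed by $\mathbf n(\Fp^{-1})$. This group and the Weyl element generate $\SL_2(F)$. So $\mu$ is fixed by $\mathbf n(F)$, and is supported on $Q(u)=0$. That set has measure zero in $J$ and in $\Fg$. Hence $\mu=0$.
\end{proof}

Since $q-1>n$, every $c\in\FC(\Fo)$ takes a unit value at some integral $\alpha$ of norm one. Over the residue class of $c$, the corresponding Cayley transform identifies integral points, and all the factors in Section \ref{ssec_cay} are units. This proves the first assertion of Theorem \ref{thm_fl}. In the split case, restriction to $|N|=1$ shows that $1_X$ and $\kappa_n1_Y$ match strongly.

\subsection{Matching of Hecke elements}

Let $E$ be split. Put $b_i(y)=a_i(y^{-1})^{-1}$ and $\Gamma_F(s)=(1-q^{s-1})/(1-q^{-s})$. The next lemma is the $p$-adic form of Gindikin's gamma integral. We include a proof that covers $m=1,2,4$ at once.

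\begin{lem}\label{lem_fe}
Let $\Psi\in C_c^\infty(J^\times)$. If $0<\Re s_1<1$ and all $\Re(s_{i+1}-s_i)$ are large, then
\[
\int_J\widehat\Psi(y)\prod_i|b_i(y)|^{s_i-1-m(i-1)}\ud y=\prod_i\Gamma_F(s_i)\int_J\Psi(x)\prod_i|a_i(x)|^{-s_i-m(n-i)}\ud x,
\]
and both integrals converge absolutely.
\end{lem}

\begin{proof}
Decompose $x=(x',u,a)$ and $y=(y',u,b)$ with respect to $e_1$. Then $b_1(y)=b-Q_{y'^{-1}}(u)$, and the other $b_i(y)$ are those of $y'$. Their product in the integrand is a product of positive powers of minors. Integrating first in $b$ shows that the left side converges.

For invertible $y'$, put
\[
R(a,y')=\iint\widehat\Psi\big(y',u,b+Q_{y'^{-1}}(u)\big)\psi(-ab)\ud u\ud b.
\]
By Fourier inversion in $b$, this function is bounded and has bounded support. By \eqref{eq_weil}, for $a\neq0$,
\[
R(a,y')=|a|^{-m(n-1)}|N(y')|^m\,\widehat{\Psi_a}(y'),\qquad\Psi_a(x'')=\int_V\Psi\big(x''+a^{-1}(u^2)',u,a\big)\ud u.
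\]
Here $(u^2)'$ is the component in $J'$, and $\Psi_a\in C_c^\infty(J'^\times)$. Tate's functional equation in $b$ turns the left side into
\[
\Gamma_F(s_1)\int_F|a|^{-s_1-m(n-1)}\int_{J'}\widehat{\Psi_a}(y')\prod_{i\geq2}|b_{i-1}(y')|^{s_i-1-m(i-2)}\ud y'\ud a.
\]
Apply induction to the inner integral, and use $a_i(x)=a_{i-1}(x'')$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm_fl}]
Define
\[
\CK\Phi(x):=\int_J\Phi(y)\,\psi(T(x^{-1},y))\left|\frac{N(y)}{N(x)}\right|^{r/2}|N(y)|^{-r}\ud y.
\]
Let $\CK_j$ be the part of the integral where $\val N(x)-\val N(y)=j$. It commutes with $G$. It preserves $C_c^\infty(J^\times)$, since a bounded subset of $J$ on which $|N|$ is constant and non-zero is relatively compact in $J^\times$. Define $\CK_j$ on $\GL_n$ by the same formula with $m=1$. By Proposition \ref{prp_fourier}, these operators preserve strong matching.

Lemma \ref{lem_fe}, with $\Psi=|N|^{-r/2}\Phi$ and $s_i=\frac12-z_i$, gives $\omega_z(\CK\Phi)=\mathbf k(t)\omega_z(\Phi)$, where
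\[
\mathbf k(t)=\prod_i\frac{1-q^{-1/2}t_i}{1-q^{-1/2}t_i^{-1}}=(-q^{-1/2})^nt_1\cdots t_n\exp\Big(\sum_{l\geq1}\frac{q^{-l/2}-q^{l/2}}{l}\sum_it_i^{-l}\Big).
\]
This does not depend on $m$. Comparing homogeneous components, we see that $\CK_j$ multiplies $\omega_z$ by the component $\mathbf k_j(t)$ of degree $j$. Dilations by $\varpi^{\pm1}$ multiply it by $(t_1\cdots t_n)^{\pm1}$. Every power sum has a non-zero coefficient in the exponential. So these polynomials generate the algebra of symmetric Laurent polynomials.

Apply the operators to the pair $(1_X,\kappa_n1_Y)$. For each symmetric Laurent polynomial $R$, we obtain a strongly matching pair of invariant functions with transforms $R\,\omega_z(1_X)$ and $R\,\omega_z(\kappa_n1_Y)$. Take $R=\widehat{\lambda_X(h)}$. By \eqref{eq_eigen} and Lemma \ref{lem_inj}, the pair is $(h\star1_X,\kappa_n\lambda_X(h)\star1_Y)$.
\end{proof}

\section{Non-vanishing of local relative characters}\label{sec_nv}

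\subsection{Density of matching functions}

Call $f\in\CS(\Fg)$ \emph{transferable} if $\Phi\approx f$ for a family in which every $J_i$ is $J$.

\begin{prp}\label{prp_dense}
Let $n=2$ or $3$, and suppose that $J$ is not Euclidean. A tempered equivariant $D$ that vanishes on all transferable functions is zero.
\end{prp}

\begin{proof}
Let $\CD$ be the space of such $D$. It is stable under multiplication by polynomials in $\chi$. By Proposition \ref{prp_fourier}, it is stable under the Fourier transform.

\emph{Step 1: $D$ vanishes on $\delta\neq0$.} Given $c$, take $(x,e)$ as in Lemma \ref{lem_sub}. Every smooth measure of small support near $\inv(x,e)$ is the image of a function on $J$, and also of a function supported on $\delta\neq0$. So $D_\FC$ vanishes near $c$. By Lemma \ref{lem_tate}, $D$ then vanishes over the separable polynomials as well.

\emph{Step 2: $D$ is supported over the polynomials $(z-\lambda)^n$.} It remains to treat $n=3$ and $y=y_1\oplus\mu$, with $\mu\in F$ and $\chi_{y_1}(\mu)\neq0$. Let
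\[
D'(y_1,\mu)=\widetilde D\big(y_1\oplus\mu,(0,1,1)\big).
\]
By Lemma \ref{lem_tate}(1), applied to each block, it suffices to show that $D'=0$. Fix a compactly supported smooth function $b(c_1,\mu)$ on $\{c_1(\mu)\neq0\}$. For $f_2\in\CS(\Mat_2)$, put $D''(f_2)=D'\big(b(\chi_{y_1},\mu)f_2(y_1)\big)$.

Order $\gamma$ so that the upper left block $J_2$ of $J$ is not Euclidean. Suppose that $\Phi_2\approx f_2$ on $J_2$. By Witt's theorem, $\Aut(J_2)(F)$ is transitive on primitive idempotents, so we may take $\Phi_2$ to be a single function with idempotent $e_2$. Put
\[
v(\tau)=(0,\tau,1),\qquad w(\tau)=\frac{\gamma^{-1}\,{}^tv(\tau)}{v(\tau)\gamma^{-1}\,{}^tv(\tau)},\qquad e(\tau)=w(\tau)v(\tau).
\]
The idempotent $e(\tau)$ lies in both $J$ and $\Fg$. Consider the maps to $J\times\CP$ and $\Fg\times\CQ$ given by
\begin{align*}
(h,x_1,\mu,\tau)&\mapsto\big(h(x_1\oplus\mu),\,he(\tau)\big),&&h\in H,\\
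(g,y_1,\mu,\tau)&\mapsto\big(g^{-1}(y_1\oplus\mu)g,\,v(\tau)g,\,g^{-1}w(\tau)\big),&&g\in\GL_3 .
\end{align*}
They are submersions over the support of $b$, for generic $\tau$. Indeed, the block diagonal elements are transversal to the orbits in $J$ and $\Fg$. The stabilizer of $e_3$ preserves the blocks, and its generic orbits in $\CP$ and $\CQ$ are open in the level sets of $T(e,e_3)$.

In both algebras,
\[
T\big(e(\tau),(x_1\oplus\mu)^i\big)=t\,T(e_2,x_1^i)+(1-t)\mu^i
\]
for the same function $t$ of $\tau$. Also $\delta(y_1\oplus\mu,v(\tau))=\pm\tau^2\chi_{y_1}(\mu)\delta(y_1)$. Choose compactly supported smooth measures $\xi(h)$, $\xi'(g)$, $\beta(\tau)$ with
\[
\int\xi=\int|\det|^{m-1}\xi'=\int|\tau|^{2m-2}\beta=1,
\]
where $\beta$ is supported on generic $\tau$. Push forward
\[
\xi\cdot b\,|\chi_{x_1}(\mu)|^{m-1}\Phi_2\cdot|\tau|^{2m-2}\beta\qquad\text{and}\qquad\xi'\cdot bf_2\cdot\beta.
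\]
The results are Schwartz measures \cite[Theorem B.2.4]{AG09}. Lemma \ref{lem_avg} turns them into a pair $\Phi\approx f$ with $D(f)=D''(f_2)$. The map $f_2\mapsto f$ is defined and continuous for all $f_2$. So $D''$ is tempered and equivariant, and vanishes on transferable functions. By the case $n=2$, which does not use this step, $D''=0$. Hence $D'=0$.

\emph{Step 3: homogeneity.} Suppose that $\CD\neq0$. Pair its elements with Schwartz functions on the center of $\Fg$. The results span a non-zero space $\CD_0$ of equivariant generalized functions on $\mathfrak{sl}_n$. They are supported on the nilpotent cone and vanish on $\delta\neq0$. The space $\CD_0$ is stable under the Fourier transform.

If $F$ is non-Archimedean, then $\psi(\beta\tr y^2)$ and its Fourier conjugate act trivially on $\CD_0$ for all $\beta\in F$. So the metaplectic group that they generate acts trivially. If $F$ is Archimedean, then $\Re\tr y^2$ and its Fourier conjugate act locally nilpotently. So $\CD_0$ is a sum of finite-dimensional $\mathfrak{sl}_2$-modules. In either case, $\CD_0$ contains a non-zero homogeneous $D$ whose degree $d$, with respect to $|\cdot|$, satisfies
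\begin{equation}\label{eq_deg}
d\geq-\tfrac12(n^2-1).
\end{equation}
Here homogeneity is understood up to a unitary character, and only under $\BR_{>0}$ in the Archimedean case.

The group $\GL_n(F)$ has finitely many orbits on pairs $(y,v)$ with $y$ nilpotent. Let the orbit of $(y,v)$ be open in the support of $\widetilde D$. Let $\lambda(t)=\diag(t^{\lambda_i})$ be such that the action
\[
(y',v')\mapsto\big(t\lambda(t)^{-1}y'\lambda(t),\,v'\lambda(t)\big)
\]
fixes $(y,v)$. Under this action, $\widetilde D$ has degree $d+(m-1)\sum\lambda_i$. Restrict $\widetilde D$ to a stable linear slice to the orbit. Near the origin, we get a non-zero combination of derivatives of the delta function. If the weights $w_j$ on the slice are non-negative, it follows that
\[
d+(m-1)\sum\lambda_i\leq-\sum w_j .
\]
The following table lists all orbits with $v\neq0$ and $\delta(y,v)=0$. Here $E_{ij}$ are the matrix units and $\varepsilon_i$ are the standard rows.
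\[
\begin{array}{|c|c|c|c|c|}
\hline
n&y&v&(\lambda_i)&(w_j)\\ \hline
2,3&0&\varepsilon_1&0&1,\dots,1\quad(n^2-1\text{ times})\\
2&E_{12}&\varepsilon_2&(1,0)&2,1\\
3&E_{13}&\varepsilon_1&(0,1,-1)&1,0,3,2\\
3&E_{13}&\varepsilon_2&(1,0,0)&1,2,1,2,1\\
3&E_{13}&\varepsilon_3&(1,0,0)&1,2,1,2,1,0\\
3&E_{12}+E_{23}&\varepsilon_2&(1,0,-1)&2,3,1\\
3&E_{12}+E_{23}&\varepsilon_3&(2,1,0)&2,3,2,1\\ \hline
\end{array}
\]
In every line $\sum\lambda_i\geq0$. So $d\leq-3$ for $n=2$, and $d\leq-6$ for $n=3$. This contradicts \eqref{eq_deg}.
\end{proof}

\begin{cor}\label{cor_nv}
Under the same hypotheses, let $\Pi_\nu$ be a component of a distinguished representation. There is a matching pair $(\Phi,f)$ with $I_{\Pi_\nu}(f)\neq0$. It can be chosen with support over any open subset of $\FC(F)$ over which $I_{\Pi_\nu}$ is not zero.
\end{cor}

\begin{proof}
The map $f\mapsto W_f$ is equivariant and non-zero, so it has dense image. The form $Z_\nu(\cdot,m)$ is non-zero, because the Kirillov model contains the smooth functions of compact support modulo $U$ \cite{GK75,Jac10,Kem15}. Hence $I_{\Pi_\nu}\neq0$.

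Choose $b\in C_c^\infty(\FC(F))$, supported in the given open set and in a Cayley chart, with $(b\circ\chi)I_{\Pi_\nu}\neq0$. In the chart, this is a tempered equivariant generalized function on $\Fg$. By Proposition \ref{prp_dense}, it is non-zero on some transferable $f$. By Section \ref{ssec_cay}, $(b\circ\chi)f$ matches a test function on $X$ supported over the support of $b$.
\end{proof}

\subsection{Auxiliary places}

\begin{lem}\label{lem_aux}
Let $n\leq3$. Let $\nu$ be good and split, and let $\Pi_\nu=\pi\boxtimes\pi^\vee$ be unramified. For each of the conditions \textup{(A)} and \textup{(B)}, there is a matching pair at $\nu$ that satisfies it and has $I_{\Pi_\nu}(f)\neq0$.
\end{lem}

\begin{proof}
In the split case,
\[
I_{\Pi_\nu}(f)=\sum_WB(\pi(f)W,W),\qquad B(W,W')=\int_{U\backslash P}W\overline{W'}\,|\det|^{m-1},
\]
where $W$ runs over an orthonormal basis of $\pi$. The Hermitian form $B$ is positive definite.

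For (A), let $\mathcal Y$ be the set of $y\in\GL_n(\Fo)$ with $y_{i+1,i}\equiv1$ and $y_{ij}\equiv0$ modulo $\Fp$ for $i>j+1$. Put $f(y)=\psi_1(\tr y)1_{\mathcal Y}(y)$. Then $\delta$ is a unit on $\mathcal Y$, and $f$ transforms by $\psi_I$ under $I^+$ on both sides. The image of $f$ on $\FC$ is a smooth measure of compact support. So $f$ has a matching function, by Lemma \ref{lem_sub}.

The vectors of $\pi$ fixed by the first congruence subgroup form the permutation representation on the flags of $\mathbb F_q^n$. It contains a generic character of $U(\mathbb F_q)$ exactly once. Hence $\pi(f)$ is $\tr\pi(f)$ times an orthogonal projection of rank one. A cyclic matrix fixes as many flags as there are ordered factorizations of its characteristic polynomial into linear factors. The reductions of the characteristic polynomials on $\mathcal Y$ are equidistributed. Therefore $\tr\pi(f)$ is a positive multiple of
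\[
\sum_{t\in(\mathbb F_q^\times)^n}\psi_1(t_1+\dots+t_n)=(-1)^n,
\]
and $I_{\Pi_\nu}(f)\neq0$.

For (B), let $\mathcal I$ be the Iwahori subgroup and $\lambda=\diag(\varpi^{n-1},\dots,\varpi,1)$. On $\pi^{\mathcal I}$, the suitably normalized operators $\pi(1_{\mathcal I\lambda^j\mathcal I})$ are the powers of one invertible operator. So $\pi(1_{\mathcal I})$ is a linear combination of those with $j\geq1$. Since $I_{\Pi_\nu}(1_{\mathcal I})>0$, we have $I_{\Pi_\nu}(1_{\mathcal I\lambda^j\mathcal I})\neq0$ for some $j\geq1$. The eigenvalues of an element of $\mathcal I\lambda^j\mathcal I$ have distinct valuations. Now apply Corollary \ref{cor_nv} to the set of separable polynomials.
\end{proof}

\subsection{Compact real places}

Let $F=\BR$ and $E=\BC$, and let $J$ be Euclidean. For integers $\mu_1\geq\dots\geq\mu_n$, the function $\prod a_i^{\mu_i}$ generates an irreducible $G$-module $V_\mu\subset\BC[X]$. It contains a non-zero $H$-invariant vector $\phi_\mu$, which is a regular function of $\chi$. For $s\in\BC$, consider the algebraic differential operator
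\[
D_s=N^{\frac{r+1}2-s}\circ N(\partial)\circ N^{s-\frac{r-1}2}
\]
on $X_\BC=J_\BC^\times$. It is $G$-invariant, and acts on $V_\mu$ by $\prod(s+\mu_i+m\rho_i)$; see \cite[Chapters VII and XI]{FK94}. Let $D'_s$ be the same operator on $Y_\BC=\GL_n$, with $m=1$. This is the Capelli operator, so
\begin{equation}\label{eq_cap}
I_{\Pi_\nu}(D_s'f)=\prod_i(s-l_i)\cdot I_{\Pi_\nu}(f),
\end{equation}
where $(l_i)$ is the holomorphic part of the infinitesimal character of $\Pi_\nu$.

\begin{lem}\label{lem_cpt}
\begin{itemize}
\item[(1)] The function $\phi_\mu$ matches a test function $f_\mu$.
\item[(2)] If $\Phi$ matches $f$, then $D_s\Phi$ matches $D'_sf$.
\end{itemize}
\end{lem}

\begin{proof}
(1) The pairs $\Phi\approx f$ form a closed subspace of $\CS(J)\oplus\CS(\Fg)$. By Proposition \ref{prp_fourier}, it is stable under multiplication by $\psi(\beta T(x,x))$ and under the Fourier conjugates of these operators. So it is stable under the metaplectic group, acting by the two Weil representations.

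The subspace contains a pair with $\Phi\geq0$ and $\Phi\neq0$: take $\Phi$ of small support near a point where $\inv$ is a submersion. Project this pair to the character by which the maximal compact subgroup acts on the Gaussian of $J$. As $T$ is definite, that character occurs once in $\CS(J)$. Hence the Gaussian is in relation $\approx$ with some $f$.

The Gaussian is a positive function of $\chi$. Multiplying by compactly supported functions of $\chi$, and using a partition of unity subordinate to Cayley charts, we obtain (1).

(2) Let $\delta_0=\delta\cdot\det^{(1-n)/2}$, for a local branch of the power. On $\delta\neq0$, the function $|\delta|_E^{1/2}$ is locally a constant multiple of $\delta_0$. Over the separable polynomials, the transposed operators have algebraic radial parts $R,R'$:
\[
{}^tD_s(b\circ\chi)=(Rb)\circ\chi,\qquad{}^tD'_s(\delta_0^{m-1}\,b\circ\chi)=\delta_0^{m-1}\,(R'b)\circ\chi .
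\]
We claim that $R=R'$. This can be checked on the real form with $E=\BR\times\BR$. Multiplication by $N$ and $\det$ preserves $\approx$. By Proposition \ref{prp_fourier}, so does the application of $N(\partial)$ and $\det(\partial)$. Hence $(D_s,D'_s)$ preserves strong matching on $N>0$. The images of strongly matching pairs include all test measures on some open subset of $\FC(\BR)$. This proves the claim.

Return to $E=\BC$, and let $b$ have compact support in the separable locus. The generalized function
\[
{}^tD'_s\big(|\delta|_E^{(m-1)/2}\,b\circ\chi\big)-|\delta|_E^{(m-1)/2}\,(Rb)\circ\chi
\]
is equivariant and vanishes on $\delta\neq0$. It is zero by Lemma \ref{lem_tate}(2). So the images of $D_s\Phi$ and $D'_sf$ agree on the separable locus, whose complement has measure zero for both.
\end{proof}

\section{Comparison between $H\backslash X$ and $P\backslash Y$}\label{sec_cmp}

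We return to the number field $k$, with $n$ arbitrary. Fix an admissible pair $(\Phi,f)$. Let $\Sigma$ be the set of split places outside $S$, and let $\CH$ be the spherical Hecke algebra of $G$ at $\Sigma$. Put
\[
\Theta_f(g):=\int_A\sum_{y\in Y(k)}f(a\,g^{-1}\cdot y)\ud a,\qquad I(f,s):=\int_{P(k)\backslash P(\BA)}\Theta_f(p)|\det p|^{s-1}\ud p.
\]

\subsection{The geometric sides}

\begin{lem}\label{lem_l2}
For every Schwartz function $\Psi$ on $X(\BA)$, we have $\theta_\Psi\in L^2([G])$. For $\phi\in C_c^\infty(G(\BA))$, the $H$-period of $R(\phi)\varphi$ converges absolutely and is continuous in $\varphi\in L^2([G])$. In particular, $\RTF(\Psi)$ converges absolutely.
\end{lem}

\begin{proof}
First let $\Psi\geq0$ have compact support. Only finitely many $c\in\FC(k)$ contribute to the restriction of $\theta_\Psi$ to $H(\BA)$, and one Cayley chart contains them all. So this restriction is bounded by a theta series on the vector space $J$.

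We apply Weil's criterion \cite{Wei65}. The non-zero weights of $H$ on $J$ are the short roots, each with multiplicity one. On a Siegel set, the theta series times the density of the Haar measure is therefore bounded by a multiple of $\prod_{\alpha\text{ long}}\max(1,|\alpha|)^{-1}$. This is integrable, since the long roots span.

The same applies to the stabilizer $H_x$ of any $x\in X(k)$, because $(X,x)$ is the pointed space attached to a twisted form of $J$. There are finitely many $G(k)$-orbits in $X(k)$, as $H^1(k,H)$ is finite. Unfolding one factor of $\|\theta_\Psi\|^2$ gives finitely many integrals of $H_x$-periods over compact sets. So $\theta_\Psi\in L^2$.

A general $\Psi$ comes, orbit by orbit, from Schwartz functions on $G$. By the Dixmier--Malliavin theorem, it is a finite sum of convolutions of Schwartz functions on $G$ with compactly supported functions on $X$. Hence $\theta_\Psi\in L^2$ in general.

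The $H$-period of $R(\phi)\varphi$ is the inner product of $\varphi$ with the theta series of a compactly supported function. This gives the second assertion. For the last one, write $\Psi=\sum\phi_i\star\Psi_i$ with $\phi_i\in C_c^\infty(G(\BA))$.
\end{proof}

\begin{prp}\label{prp_geo}
For $h\in\CH$, the integral $I(\lambda_X(h)\star f,s)$ converges absolutely for $\Re s>1$, and
\[
\RTF(h\star\Phi)=\prod_{i=1}^{n-1}\zeta^S(im)^{-1}\cdot I(\lambda_X(h)\star f,m).
\]
\end{prp}

\begin{proof}
Matching is preserved by $A$, and only a compact part of $A$ contributes. So we may work with one $a\in A$ at a time, and we omit it. On each side, only finitely many $c\in\FC(k)$ contribute, and they are separable by (B). Fix such a $c$ and a rational volume element on the tangent space at $c$. Write $\Phi'=h\star\Phi$ and $f'=\lambda_X(h)\star f$.

The fiber $X_c$ is homogeneous under the simply connected group $H$. Its geometric stabilizer is $\SL_2^n$ or $\mathrm{Spin}_8$, which is also semisimple and simply connected. Hence $X_c$ satisfies the Hasse principle \cite{Bor93}. The map $H(k)\backslash X_c(k)\to H(\BA)\backslash X_c(\BA)$ is bijective, by the Hasse principle for simply connected groups \cite{PR94}. The stabilizers have Tamagawa number one \cite{Kot88}. The contribution of $c$ to $\RTF(\Phi')$ is therefore
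\[
\int_{X_c(\BA)}\Phi'=\prod_\nu\big(\text{density of }\chi_*(\Phi'_\nu\ud x)\text{ at }c\big).
\]

By (A), only points with $\delta\neq0$ contribute on $Y$. Those over $c$ form one free $P(k)$-orbit, with representative $y_c$. They contribute
\[
\prod_\nu\int_{P(k_\nu)}f'_\nu(p^{-1}y_cp)|\det p|^{s-1}\ud p.
\]
Each factor converges for $\Re s\geq1$. Indeed, up to a constant, it is the integral of $f'_\nu|\delta|_E^{(s-1)/2}$ over a closed conjugacy class. Almost every factor is $\zeta_{K,\nu}(s)/\zeta_\nu(ns)$, where $K$ is the centralizer of $y_c$ in $\Mat_n(k)$. So the product converges for $\Re s>1$.

Take $s=m$. If we use the gauge form on $P$, the local integral is the density of $\chi_*(f'_\nu|\delta|_E^{(m-1)/2}\ud y)$ at $c$, up to absolute values of rational constants. These disappear by the product formula. Outside $S$, the gauge form gives $P(\Fo)$ the volume $\prod_{i<n}(1-q^{-i})$. Its product with $\kappa_n$ is $\prod_{i<n}(1-q^{-im})$. The densities are continuous on the separable locus, so the identity follows from the matching at $S$ and Theorem \ref{thm_fl}.
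\end{proof}

\subsection{The spectral side}

For a smooth function $\Theta$ of uniform moderate growth on $\GL_n(E)\backslash\GL_n(\BA_E)$, let $W_\Theta$ be its Whittaker function for the character $\psi(\tr_{E/k}(\iota\,\cdot))$. Put
\[
Z(\Theta,s):=\int_{U(\BA)\backslash P(\BA)}W_\Theta(p)|\det p|^{s-1}\ud p.
\]
On the diagonal of $\GL_{n-1}(\BA_E)$, the usual gauge estimate bounds $W_\Theta$ by a fixed power of the height times a rapidly decreasing function of the simple roots. It follows that, for every $M$ and all large $\sigma$,
\begin{equation}\label{eq_gauge}
|\det g|_E^\sigma\,|W_\Theta(g)|\ll\|g\|^{-M}\qquad(g\in\GL_{n-1}(\BA_E)),
\end{equation}
where the height is taken modulo $U$. In particular, for a fixed level and exponent of growth, $Z(\cdot,s)$ is a continuous linear form when $\Re s$ is large.

When $E$ is split, $\Theta_f$ is the automorphic kernel, and $Z(\Theta_f,s)$ is a Kuznetsov formula weighted by $L(s,\pi\times\pi^\vee)$.

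\begin{lem}\label{lem_unfold}
If $f$ satisfies \textup{(A)}, then $I(f,s)=Z(\Theta_f,s)$ for large $\Re s$.
\end{lem}

\begin{proof}
Expand $\Theta_f$ along the columns of $P$, one factor at a time if $E$ is split. For $1\leq j<n$, a degenerate term appears. It transforms on the left, under the unipotent radical of type $(j,1,\dots,1)$, by a character that is non-trivial exactly on the simple roots with index greater than $j$. We claim that these terms vanish on $P(\BA_E)$.

The claim is local at a place above the one in (A). After a translation by a diagonal matrix, we have a function $\varphi$ on $P(F)$ with left character $\psi_1(\sum_{i>j}u_{i,i+1})$ and right character $\psi_I$ under $I^+\cap P$, or with the inverses of both. Suppose that $\varphi(g)\neq0$ for some $g\in\GL_{n-1}(F)$, and compare the two characters on the integral points of the last column. For $j=n-1$, this is a contradiction. For $j<n-1$, it shows that the last row of $g$ is $(0,\dots,0,1)$ modulo $\Fp$. Then $g$ lies in the mirabolic subgroup of $\GL_{n-1}$ times $I^+\cap P$, and the claim follows by induction on $n$.

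Thus
\[
\Theta_f(p)=\sum_{\beta\in U(E)\backslash P(E)}W_{\Theta_f}(\beta p)\qquad(p\in P(\BA_E)),
\]
as for a cusp form. By \eqref{eq_gauge}, the sum of the absolute values is integrable against $|\det p|^{\Re s-1}$ over $P(k)\backslash P(\BA)$ for large $\Re s$. The unfolding of \cite{JS81,Fli88} uses only this expansion and absolute convergence.
\end{proof}

We need two results from the literature. The first is the spectral expansion
\begin{equation}\label{eq_spec}
\Theta_f(g)=\int\Theta_{f,\xi}(g)\ud\xi,
\end{equation}
which converges absolutely for every Schwartz function $f$ and every $g$. Here $\xi$ runs over representations $\Pi_\xi$ unitarily induced from discrete automorphic representations of Levi subgroups. The map $f\mapsto\Theta_{f,\xi}$ is continuous and equivariant, with values in the Eisenstein series of $\Pi_\xi$. The cuspidal terms are the orthogonal projections of $\Theta_f$. For a field $E$, this is the main theorem of P.-H.~Chaudouard \cite{Cha25}. For split $E$, it is the expansion of the automorphic kernel \cite[Section 4]{Art78}, which extends to Schwartz functions by factorization.

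The second concerns a unitary generic representation $\Pi_\nu$ and the integrals
\[
Z(s,W,\phi)=\int_{U(k_\nu)\backslash\GL_n(k_\nu)}W(g)\phi(v_0g)|\det g|^s\ud g.
\]
They converge for $\Re s\geq1$. The quotient by $L(s)=L(s,\Pi_\nu,\As)$ is entire and of finite order in vertical strips, and
\begin{equation}\label{eq_lfe}
\frac{Z(1-s,\widetilde W,\widehat\phi)}{L(1-s,\Pi_\nu^\vee,\As)}=\varepsilon(s)\frac{Z(s,W,\phi)}{L(s)} .
\end{equation}
Here $\widetilde W(g)=W(w_0\,{}^tg^{-1})$, with $w_0$ the long Weyl element. The factor $\varepsilon(s)$ is the Asai $\varepsilon$-factor times a factor whose absolute value does not depend on $\Pi_\nu$. See \cite{BP21b}, and \cite{JPSS83,Jac09} in the split case.

\begin{prp}\label{prp_spec}
Each $Z(\Theta_{f,\xi},s)$ continues holomorphically to a neighborhood of $\Re s\geq2$. We have $\int|Z(\Theta_{f,\xi},m)|\ud\xi<\infty$, and
\[
I(\lambda_X(h)\star f,m)=\int\widehat{\lambda_X(h)}(\Pi_\xi)\,Z(\Theta_{f,\xi},m)\ud\xi\qquad(h\in\CH).
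\]
Only isobaric sums of unitary cuspidal representations contribute.
\end{prp}

\begin{proof}
The seminorm $f_\infty\mapsto\int|\Theta_{f,\xi}(g)|\ud\xi$ is finite and lower semicontinuous on a Fr\'echet space, so it is continuous. Apply this to translates and derivatives of $f$, and use the Sobolev inequality. We obtain an exponent $M_0$ such that
\begin{equation}\label{eq_int}
\int\sup_g\|g\|^{-M_0}|R(\partial)\Theta_{f,\xi}(g)|\ud\xi<\infty
\end{equation}
for every $\partial$ in the enveloping algebra. With Lemma \ref{lem_unfold}, this proves the identity with $m$ replaced by any $s$ of large real part. The left side is holomorphic for $\Re s>1$. It is therefore enough to bound $Z(\Theta_{f,\xi},s)$ by the seminorms in \eqref{eq_int}, uniformly in $\xi$ and locally uniformly near $\Re s\geq2$.

If the Whittaker function $W$ of $\Theta_{f,\xi}$ is non-zero, then $\Pi_\xi$ is generic, so it is induced from cuspidal representations. The unramified computation gives
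\begin{equation}\label{eq_euler}
Z(\Theta_{f,\xi},s)=\frac{L^S(s,\Pi_\xi,\As)}{\zeta^S(ns)}\,Z_S(W,s).
\end{equation}
By the bound of \cite{LRS99}, the Euler product converges for $\Re s>2-\frac2{n^2+1}$, uniformly in $\xi$.

For the factor at $S$, write $f$ as a finite sum of convolutions with functions in $C_c^\infty(\GL_n(k_S))$. This expresses $Z_S(W,s)$ as a finite sum of integrals $Z(s,W',\phi_s)$ over $k_S$. The functions $W'$ again satisfy \eqref{eq_int}. The functions $\phi_s$ are holomorphic in $s$ and independent of $\xi$. So it suffices to bound $Z(s,W',\phi)$ for $\phi$ in a bounded set.

Write $L_S=L_{\mathrm{fin}}L_\infty$ and $L_\infty(s)=\prod_j\Gamma_\BR(s+\mu_j)$. Since $\Pi_\xi$ is unitary and generic, $\Re\mu_j>-1$, the inverse roots of the finite factors have absolute value less than $q$, and the factor of the contragredient is $\overline{L_S(\bar s)}$. Let $B$ be a large integer, and put
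\[
b(s)=\prod_j\prod_{i=0}^{B-1}(s+\mu_j+2i),\qquad\mathcal Z(s)=e^{s^2}\,b(s)\,L_{\mathrm{fin}}(s)^{-1}Z(s,W',\phi).
\]
As $b(s)L_\infty(s)$ is a constant multiple of $L_\infty(s+2B)$, the function $\mathcal Z$ is holomorphic on $|\Re s-\frac12|\leq B$.

On the right edge of this strip, the integral converges by the gauge estimate. There $\mathcal Z$ is bounded by a seminorm of $W'$ times a power of $1+\max|\mu_j|$. On the left edge, $1-\bar s=s+2B$. So $b(s)$ cancels, in absolute value, the quotient of Archimedean factors in \eqref{eq_lfe}. The factor $|\varepsilon(s)|$ is bounded below there, because conductors are bounded below. We obtain the same kind of bound on the left edge.

By the Phragm\'en--Lindel\"of principle, the bound holds on the strip, first for finite sums of pure tensors and then by continuity. For $\Re s\geq\frac32$, the factor $b(s)L_{\mathrm{fin}}(s)^{-1}$ is bounded below uniformly. Finally, $\max|\mu_j|$ is bounded in terms of the infinitesimal character. Its powers can be absorbed by applying finitely many elements of the center of the enveloping algebra to $W'$.
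\end{proof}

\begin{lem}\label{lem_cusp}
The term of a distinguished $\Pi$ in Proposition \ref{prp_spec} is
\[
Z(\Theta_{f,\Pi},m)=c_E\,\frac{L^S(m,\Pi,\As)}{\zeta^S(nm)\,L^{S,*}(1,\Pi,\As\otimes\eta)}\prod_{\nu\in S}I_{\Pi_\nu}(f_\nu).
\]
The other cuspidal terms are zero.
\end{lem}

\begin{proof}
Give the subgroups on which $|\det|=1$ the quotient measures by $\mathrm d\log|\det|$, over each field concerned. Let $\varphi\in\Pi$ be unramified outside $S$, with Whittaker function $W$. The residues at $s=1$ of the integrals of \cite{JS81,Fli88} give
\[
\|\varphi\|^2=L^{S,*}(1,\Pi\times\Pi^\vee)\langle W,W\rangle_S,\qquad\int_{\GL_n(k)\backslash\GL_n(\BA)^1}\varphi=L^{S,*}(1,\Pi,\As)\,Z_S(W,1);
\]
compare \cite[Section 3]{Zha14b}. The second integral vanishes if $\Pi$ is not distinguished.

By Hilbert's Theorem 90, the inner product $\langle\Theta_f,\varphi\rangle$ unfolds to $c_E$ times the integral of $f$ against the conjugate periods of the translates of $\varphi$. The factor $\frac12$ for a field $E$ comes from $|\det|_E=|\det|^2$ on $\GL_n(\BA)$. Hence the Whittaker function of $\Theta_{f,\Pi}$ at $S$ is
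\[
c_E\,\frac{L^{S,*}(1,\Pi,\As)}{L^{S,*}(1,\Pi\times\Pi^\vee)}\bigotimes_{\nu\in S}W_{f_\nu}.
\]
Now use \eqref{eq_euler} and $L(s,\Pi\times\Pi^\vee)=L(s,\Pi,\As)L(s,\Pi,\As\otimes\eta)$.
\end{proof}

\subsection{Separation of the spectrum}

\begin{proof}[Proof of Theorem \ref{thm_cmp}]
For $\nu\in\Sigma$, choose a compact set $\Omega_\nu$ of Hermitian Satake parameters of $G(k_\nu)$. We require it to contain the unitary parameters, and the parameters of $\sigma(t)$ for all unitary representations of $\GL_n(k_\nu)$ with parameter $t$. Put $\Omega=\prod\Omega_\nu$. The Satake transforms of $\CH$ separate points and are closed under complex conjugation. So they are dense in $C(\Omega)$.

By Lemma \ref{lem_l2}, $\RTF(h\star\Phi)$ is a finite sum of matrix coefficients of $R(h)$ on $L^2([G])$. By the spectral theorem, it is the integral of $\widehat h$ against a finite complex measure on $\Omega$. By Proposition \ref{prp_spec}, the same holds for $I(\lambda_X(h)\star f,m)$. By Proposition \ref{prp_geo}, the first measure is $\prod_{i<n}\zeta^S(im)^{-1}$ times the second.

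Evaluate them on the Borel set of points that agree with the parameter of $\sigma(t_\nu)$ for almost all $\nu\in\Sigma$, where $t_\nu$ comes from $\Pi$. In a continuous family of Eisenstein series on $G$, a given Satake parameter at $\nu$ occurs only on a set of measure zero. So the first measure gives $\RTF_\Pi(\Phi)$.

For the second measure, we claim that $t\mapsto\sigma(t)$ is injective on the parameters of unitary generic representations. This is clear for $m=2$. For $m=4$, we have $q^{-1/2}<|t_i|<q^{1/2}$ and $|t_1t_2t_3|=1$. The numbers $t_iq^3$ are then exactly those in \eqref{eq_27} of absolute value greater than $q^{5/2}$. This proves the claim.

If $\Theta_{f,\xi}\neq0$, then the two factors of $\Pi_\xi$ at a split place are dual to each other, by equivariance. Hence each $\Pi_\xi$ that contributes agrees with $\Pi$ at almost all places of $E$ of degree one over $k$. An isobaric automorphic representation is determined by these components. This is \cite{JS81} for split $E$, and D.~Ramakrishnan's theorem \cite[Theorem A]{Ram18} for a field $E$. So the second measure gives $Z(\Theta_{f,\Pi},m)$, and Lemma \ref{lem_cusp} completes the proof.
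\end{proof}

\section{The lifting to $E_6$}\label{sec_lift}

It remains to identify the local factors at compact places. We deduce their non-vanishing from the comparison itself.

\begin{prp}\label{prp_cpt}
Let $F=\BR$ and $E=\BC$, and let $J$ be Euclidean. Let $\Pi_\mu$ be induced from the characters $(z/\bar z)^{-\mu_i-m\rho_i}$. Then $I_{\Pi_\mu}(f_\mu)\neq0$.
\end{prp}

\begin{proof}
Take auxiliary global data $k=\BQ$, $E=\BQ(\sqrt{-1})$, $\gamma=1$, with $C$ definite. At infinity, take the pair $(\phi_\mu,f_\mu)$ of Lemma \ref{lem_cpt}.

Let $p$ be a good split prime. Let $\varrho\in\GL_n(\BQ_p)$ have entries $1$ on the subdiagonal, $p^{-1}$ in the upper right corner, and $0$ elsewhere. Put $f_p(y)=\psi_1(\tr y)1_{\varrho I^+}(y)$. For $u\in I^+$,
\[
f_p(\varrho u)=\psi_1\Big(\sum_iu_{i,i+1}+p^{-1}u_{n1}\Big).
\]
This is an affine generic character normalized by $\varrho$, so $f_p$ is a supercusp form \cite{GR10}. The inverses of the elements of its support have Eisenstein characteristic polynomials. Its image on $\FC(\BQ_p)$ is smooth, and it is non-zero because $f_p$ is a function of $\chi$ on its support. By Lemma \ref{lem_sub}, there is a matching $\Phi_p$ such that (A) and (B) both hold at $p$.

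By weak approximation, there is a separable $c\in\FC(\BQ)$ at which the densities at $\infty$ and $p$ are non-zero. Choose $S$, containing at least one more prime, so that $c$ has separable reduction outside $S$. At the remaining primes of $S$, choose matching pairs whose images are characteristic measures of neighborhoods of $c$. Take these so small that no other rational point contributes.

The proof of Proposition \ref{prp_geo} gives $I(f,m)\neq0$. Since $f_p$ is a supercusp form, only cuspidal terms occur in Proposition \ref{prp_spec}. So there is a distinguished $\Pi$ with $I_{\Pi_\nu}(f_\nu)\neq0$ for all $\nu\in S$.

By Lemma \ref{lem_cpt}(2), the function $\big(D'_s-\prod(s+\mu_i+m\rho_i)\big)f_\mu$ matches zero. Use it in place of $f_\mu$ in Theorem \ref{thm_cmp}. We find that $I_{\Pi_\infty}$ vanishes on it. By \eqref{eq_cap}, the holomorphic infinitesimal character of $\Pi_\infty$ consists of the integers $l_i=-\mu_i-m\rho_i$.

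Now $\Pi_\infty$ is induced from characters $z^{l_i}\bar z^{l_i'}$ with $l_i-l_i'\in\BZ$. It is unitary and generic, so $|\Re(l_i+l_i')|<1$. Hence $l'_i=-l_i$, and $\Pi_\infty=\Pi_\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_lift}]
Choose a finite set of places outside which all places are good and $\Pi$ is unramified. Add two further split places, and call the result $S$. At these two places, take the pairs of Lemma \ref{lem_aux}, one for (A) and one for (B).

At a Euclidean place, the hypothesis says that $\Pi_\nu=\Pi_\mu$ for the decreasing sequence of integers $\mu_i=-l_{n+1-i}-m\rho_i$. Take $(\phi_\mu,f_\mu)$ there. At every other place of $S$, take the pair of Corollary \ref{cor_nv}.

This gives an admissible pair $(\Phi,f)$. By these results and Proposition \ref{prp_cpt}, all the factors $I_{\Pi_\nu}(f_\nu)$ are non-zero. The value $L^S(m,\Pi,\As)$ is non-zero, since its Euler product converges absolutely. By Theorem \ref{thm_cmp}, $\RTF_\Pi(\Phi)\neq0$.

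By Lemma \ref{lem_l2}, the $H$-period is then non-zero on the projection of $\theta_\Phi$ to some discrete lift $\tau$ of $\Pi$. At a Euclidean place, $\theta_\Phi$ is $V_\mu$-isotypic, so $\tau_\nu=V_\mu$. This module has the extreme weight $\prod a_i^{-\mu_i}$, which is conjugate to $\prod a_i^{l_i-m\rho_i}$.
\end{proof}

\end{document}
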